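# A second main theorem for general hypersurfaces, and Kobayashi's conjecture in degree $2n+o(n)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a second main theorem for general fixed or slowly moving hypersurfaces of degree $d$ in $\mathbb P^n$. For one fixed hypersurface it bounds the defect of every nonconstant entire curve by $\big(2n+O(n^{4/5}+n^{1/5}\log d)\big)/d$. Up to the logarithm, this is the decay in $d$ conjectured by Griffiths. As a consequence, the hypersurfaces of degree $d\ge 2n+Cn^{4/5}$ in a dense Zariski open set are Kobayashi hyperbolic, and so are their complements. The coefficient $2$ is optimal.

## 1. Introduction

Let $n\ge2$, and let $S_d$ be the space of complex forms of degree $d$ in $x_0,\dots,x_n$. For a holomorphic curve $f:\mathbb C\to\mathbb P^n$ we write $T_f$ for the characteristic, $N_f^{[k]}$ for the counting function truncated at level $k$, and
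$$\delta_f(Q)=\liminf_{r\to\infty}\Big(1-\frac{N_f(r,Q)}{d\,T_f(r)}\Big).$$
The sign $\|$ means "for $r$ outside a set of finite measure".

A *moving hypersurface* is a form with meromorphic coefficients. It is *slowly moving* if $\|\,T(r,a)=o(T_f(r))$ for each coefficient $a$. A family is in *general position* if the resultant of any $n+1$ members is not identically zero.

### Previous results

For algebraically nondegenerate curves, Ru [R] proved $\sum\delta_f(Q_i)\le n+1$. Dethloff and Tan [DT] extended this to moving hypersurfaces, with truncation. Eremenko and Sodin [ES] proved the bound $2n$ without nondegeneracy. These bounds and their later refinements (see [DQ]) do not improve with the degree, and they say nothing about a single hypersurface.

Griffiths conjectured the bound $(n+1)/d$ for normal crossing hypersurfaces of degree $d$ and nondegenerate curves. (A proof is claimed in arXiv:2203.10985. Later work such as [H] still treats the statement as a conjecture, and we do not use it.) The best results known to me in arbitrary dimension are the following.

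* For a general hypersurface of very large degree, Huynh–Vu–Xie [HVX] and Brotbek–Deng [BD] proved $\|\,T_f\le N_f^{[1]}+O(\log rT_f)$. This gives $\delta_f\le1-1/d$.
* Huynh [H] obtained $\delta_f=O(n^2/d)$ for special hypersurfaces of Fermat–Waring type. He conjectured $\delta_f\le2n/d$ for a generic hypersurface and all nonconstant curves.
* General hypersurfaces of large degree are hyperbolic, by Siu [S] and Brotbek [B]. The best asymptotic bound valid on a Zariski open set is $d\ge16(2n-3)^3(10n-11)$, due to Bérczi–Kirwan [BK].
* For large $n$, Guo–Hou–Xie [GHX] reach the sharp degrees $2n-2$ for hypersurfaces and $2n+1$ for complements, for *almost every* equation in the sense of measure. They note that this does not imply the result for very general equations, and they ask about Zariski open sets.

### New results

A *general family* $Q_1,\dots,Q_q$ of degree $d$ means either of the following.

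* **Fixed case.** The tuple lies outside a proper algebraic subset of $S_d^q$.
* **Moving case.** $Q_i=Q_i^0+G$. Here the $Q_i^0$ are arbitrary moving hypersurfaces of degree $d$ in general position, and $G$ lies outside a proper algebraic subset of $S_d$ depending only on the $Q_i^0$.

The excluded sets do not depend on $f$.

**Theorem 1.** *There are an absolute constant $C$ and constants $C_n$ with the following property. Put*
$$\gamma=2n+C\big(n^{4/5}+n^{1/5}\log(qd)\big),\qquad k=\lceil C_n\log(2qd)\rceil .$$
*Assume $d>\gamma$ if $q=1$, and $d\ge2\gamma$ if $q\ge2$. Let $Q_1,\dots,Q_q$ be a general family of degree $d$. Let $f$ be a curve whose image lies in no algebraic curve, and for which the $Q_i$ are slowly moving. Then $Q_i(f)\not\equiv0$ for all $i$, and*
$$\|\quad\big(qd-\min(q,n)\,\gamma\big)T_f(r)\le\sum_{i=1}^qN_f^{[k]}(r,Q_i)+o(T_f(r)).\tag{1}$$
*For curves with Zariski dense image, the same statement also holds with $\gamma=C_n(\log 2qd)^{1/(n-1)}$.*

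In particular $\sum\delta_f(Q_i)\le\min(q,n)\gamma/d$. In the next theorem $\gamma$ and $k$ have their displayed values with $q=1$.

**Theorem 2.** *If $d>\gamma$, every hypersurface $D$ of degree $d$ in a dense Zariski open set has the following properties.*

1. *$D$ contains no nonconstant entire curve.*
2. *Every transcendental $f$ satisfies $\|\ (d-\gamma)T_f(r)\le N_f^{[k]}(r,D)+o(T_f(r))$.*
3. *Every nonconstant $f$ satisfies $\delta_f(D)\le\gamma/d$.*

**Corollary 3.** *There is an absolute constant $C'$ such that, for $n\ge2$ and $d\ge2n+C'n^{4/5}$, a Zariski general hypersurface $D\subset\mathbb P^n$ of degree $d$ is Kobayashi hyperbolic, and $\mathbb P^n\setminus D$ is hyperbolically embedded in $\mathbb P^n$.*

The coefficient $2$ cannot be lowered. Hypersurfaces of degree $2n-3$ contain lines, and a general hypersurface of degree $2n$ meets some line in only two points (see [GHX, §1.1]).

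We do not prove the exact conjectures. Error terms remain, the constant $n+1$ for nondegenerate curves is not reached, and the hypersurfaces must be general.

### Method

We follow Siu's plan [S], which grew out of work of Clemens, Ein and Voisin. One constructs a differential polynomial and differentiates it along the universal hypersurface. The cost of a differentiation normally grows with the jet order. We reduce it to almost $1$ by constructing the deformations along the given curve and adding a few moving coefficients to the equation (Lemma 9). Moving targets are therefore used even when $D$ is fixed.

The probabilistic count in §3 is inspired by Demailly [D], and the limiting degree in §4 by McQuillan [M]. The principle that a few expensive deformation directions can be tolerated appears in an analytic form in [GHX].

## 2. The main proposition

Fix $n,q,d$. A *type* consists of positive integers $p,\beta,\delta,\kappa,\Lambda$ with $\Lambda\ge10$, and a real number $\varepsilon>0$. In §§2–6 we put
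$$k=6\kappa\Lambda,\qquad u=2(n+1)\binom{p+\beta}{p},\qquad c=\max(1+\varepsilon,\beta),$$
$$e_1=(p+2)(2+\log k),\qquad e_2=4(\delta+1)\log\Lambda+\frac{2u}\kappa,\qquad \gamma_0=\frac{(1+c)e_1+ce_2}{\log\Lambda}.$$
The type is *admissible* if
$$\kappa\ge3(p+1)\log(qdk)\qquad\text{and}\qquad\gamma_0<d.\tag{2}$$
The second inequality implies $\beta,\delta\le d$, $d\ge8$ and $e_2\le dk$.

Let $H_f$ be the Hilbert function of the Zariski closure of $f(\mathbb C)$. We say that $f$ *has this type* if the following hold.

* **(T1)** $H_f(\delta)\ge(k+1)(1+\delta/\varepsilon)$.
* **(T2)** There are linear forms $\ell=(\ell_0,\dots,\ell_p)$, a form $A$ of degree $\beta-1$, and forms $B=(B_0,\dots,B_n)$ of degree $\beta$, such that along $f$ we have $B(\ell(x))=A(\ell(x))\,x$ and $A(\ell(x))\not\equiv0$.

Condition (T2) always holds for $p=n$, $\beta=1$.

**Proposition 4.** *Fix an admissible type, with $2\gamma_0\le d$ if $q\ge2$. For a general family, every transcendental $f$ of this type for which the family is slowly moving satisfies $Q_i(f)\not\equiv0$ for all $i$, and satisfies (1) with $\gamma_0$ in place of $\gamma$.*

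We prove this in §§3–6 and choose the types in §7.

## 3. The auxiliary polynomial

Let $\Omega$ be an algebraically closed field containing the meromorphic functions on $\mathbb C$. In this section all spaces are taken over $\Omega$, and series in $t$ are taken modulo $t^{k+1}$.

A *jet target* $\mathbf Q$ is a $q$-tuple of forms $\mathbf Q_i$ of degree $d$ with coefficients in $\Omega[t]/(t^{k+1})$. Moving hypersurfaces define a jet target by the Taylor expansions $a(z+t)$ of their coefficients.

Let $\Theta$ be the variety of triples $\theta=(B,y_0,y_1)$. Here $B$ consists of $n+1$ forms of degree $\beta$ in $p+1$ variables, and $y_0,y_1$ are linear forms in $x$ with $y_0\circ B\neq0$. Then $\dim\Theta\le u$.

Introduce as indeterminates the coefficients of a form $\tau$ of degree $d$, and the coefficients of
$$w_a(t)=\sum_{j=0}^kw_{aj}t^j\quad(0\le a\le p),\qquad b_s(t)=\sum_{j=0}^kb_{sj}t^j\quad(0\le s\le\delta).$$
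Put
$$\Psi_i(t)=\sum_{j=0}^k\Psi_{ij}t^j=\left(\frac{\mathbf Q_i+\tau+\sum_sb_s(t)\,y_0^{d-s}y_1^s}{y_0^d}\right)\big(B(w(t))\big).\tag{3}$$
Then $\Psi_{ij}=b_{0j}+g_{ij}$, where $g_{ij}$ does not involve $b_{00},\dots,b_{0k}$. For each $i$ we can therefore use the $\Psi_{ij}$ as variables in place of the $b_{0j}$, allowing coefficients rational in $w$.

A polynomial $P\in\Omega[w,b,\tau]$ is *auxiliary* for $(\mathbf Q,\theta)$ if, for some integer $N\ge1$:

* **(A1)** $P$ is homogeneous in $w$ of degree at most $e_1N$;
* **(A2)** some monomial occurring in $P$ has degree at most $e_2N$ in $(b,\tau)$;
* **(A3)** for each $i$, the expansion of $P$ in $\Psi_{i0},\dots,\Psi_{ik}$ has no term of degree less than $N\log\Lambda$.

**Lemma 5.** *Fix $(\mathbf Q,\theta)$ and a decomposition $S_d=U\oplus U'$ with $\dim U\le u$. Write $\tau=\tau'+\tau''$ accordingly. For large $N$ there is a nonzero $P$ satisfying (A1) and (A3), of degree at most $e_2N$ in $(b,\tau')$.*

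*Proof.* We solve linear equations over $\Omega(\tau'')$ and then clear denominators. Give $w_{aj}$ weight $j$, give $b_{sj}$ weight $j+\kappa$, and give the coordinates of $\tau'$ weight $\kappa$. Let $w^+$ denote the $w_{aj}$ with $j\ge1$, and let $B_*=y_0(B(w(0)))$. Then $B_*^{d+k}g_{ij}$ is a polynomial of degree $\beta(d+k)$ in $w$ and of weight at most $j+\kappa$.

Consider monomials in $(w^+,b,\tau')$. Call one *allowed* if its degree in $w^+$ is at most $(p+2)(1+\log k)N$ and its degree in $(b,\tau')$ is at most $e_2N$. Call one *low* if its degree in $b_{00},\dots,b_{0k}$ is less than $N\log\Lambda$. Let $a_\omega$ and $l_\omega$ count the allowed and the low monomials of weight at most $\omega$.

We seek $P$ as a combination of allowed monomials of weight at most $\omega$, with coefficients of degree at most $N$ in each $w_{a0}$. There are $(N+1)^{p+1}a_\omega$ unknowns.

Substitute $b_{0j}=\Psi_{ij}-g_{ij}$ and multiply by $B_*^{(d+k)\lfloor e_2N\rfloor}$. If $\Psi_{ij}$ is given weight $j+\kappa$, the result has weight at most $\omega$. Its degree in each $w_{a0}$ is at most
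$$N\big(1+\beta(d+k)e_2\big)\le Nd^3k^2.$$
So (A3) imposes at most $q(N+1)^{p+1}(d^3k^2)^{p+1}l_\omega$ equations. It suffices to find $\omega$ with
$$a_\omega>q(d^3k^2)^{p+1}l_\omega.\tag{4}$$

Choose a monomial at random, with probability proportional to $\exp(-\text{weight}/N)$. Its exponents are independent geometric variables. After division by $N$ they converge in law, as $N\to\infty$, to independent exponential variables whose means are the reciprocals of the weights.

In this limit the degree in $w^+$ has mean at most $(p+1)(1+\log k)$. The degree in $(b,\tau')$ has mean at most $e_2/2$, because
$$\sum_{j=0}^k\frac1{j+\kappa}\le\log\frac{k+\kappa}{\kappa-1}\le2\log\Lambda.$$
By Markov's inequality and independence, the limiting probability of being allowed is at least $1/(2(p+2))$.

Let $X$ be the limiting degree in the $b_{0j}$. The limiting probability of being low is at most
$$\Lambda^\kappa\,\mathbb E\,e^{-\kappa X}=\Lambda^\kappa\prod_{j=0}^k\frac{j+\kappa}{j+2\kappa}=\Lambda^\kappa\prod_{j=0}^{\kappa-1}\frac{\kappa+j}{k+1+\kappa+j}\le\Big(\frac{2\kappa\Lambda}k\Big)^\kappa=3^{-\kappa}.$$

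For finite $N$, the ratio of the two probabilities is $\sum_\omega a_\omega e^{-\omega/N}\big/\sum_\omega l_\omega e^{-\omega/N}$. By (2), $3^\kappa>2(p+2)q(d^3k^2)^{p+1}$. Hence for large $N$, (4) holds for some $\omega$.

The solution has degree at most $e_1N$ in $w$. Since the $\Psi_{ij}$ are homogeneous of degree $0$ in $w$, any nonzero homogeneous component of it is again a solution. ∎

**Lemma 6.** *For a general family, with jet target $\mathbf Q$, an auxiliary polynomial exists for every $\theta\in\Theta$.*

*Proof.* Let $\mathcal G_M$ be the set of pairs $(\mathbf Q,\theta)$ having an auxiliary polynomial of total degree at most $M$, with $N\le M$. It is defined by rank conditions, so it is constructible.

Fix $(\mathbf Q,\theta)$, and write $\mathbf Q+G=(\mathbf Q_i+G)_i$. For each $U\subset S_d$ of dimension $\min(u,\dim S_d)$, take $P_U$ from Lemma 5. Let $h_U$ be one of its nonzero coefficients as a polynomial in $(w,b,\tau')$. It is a polynomial function on $S_d/U$. If $h_U(G)\ne0$, then $P_U(w,b,G+\tau)$ is auxiliary for $(\mathbf Q+G,\theta)$.

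An irreducible subvariety of $S_d$ of codimension at most $u$ dominates $S_d/U$ for general $U$. So the common zero set of the $h_U$ has codimension greater than $u$ (we give the empty set infinite codimension). Finitely many $h_U$ define this set. Thus for some $M$,
$$\operatorname{codim}\{G:(\mathbf Q+G,\theta)\notin\mathcal G_M\}>u.\tag{5}$$
The sets of pairs satisfying (5) are constructible, increase with $M$, and cover all pairs. Since $\Omega$ is uncountable, a single $M$ works for all pairs.

Let $\mathcal B$ be the constructible set of those $\mathbf Q$ for which $(\mathbf Q,\theta)\notin\mathcal G_M$ for some $\theta$. Since $\dim\Theta\le u$, (5) shows that $\{G:\mathbf Q+G\in\mathcal B\}$ is not dense in $S_d$, for any $\mathbf Q$. In particular $\mathcal B\cap S_d^q$ is not dense in $S_d^q$. Finally, the complex points of a hypersurface defined over $\Omega$ lie in a complex hypersurface. This proves the lemma in both the moving and the fixed case. ∎

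If $\theta$ is complex, linear algebra lets us choose $P$ with coefficients in the $\mathbb C$-algebra generated by the coefficients of $\mathbf Q$. We may also assume that the $Q_i$ are in general position, which is a nonempty open condition in both cases.

## 4. From an entire curve to a degree function

Fix such a family and a curve $f$ as in Proposition 4. Write $T=T_f$, so that $\log r=o(T(r))$. Let $F=(F_0,\dots,F_n)$ be a reduced representation, say with $F_0\not\equiv0$.

Let $K_0$ be the differential field generated over $\mathbb C$ by the coefficients of the $Q_i$. Let $K$ be the differential field generated over $K_0$ by $F_0'/F_0$ and the $F_a/F_0$.

**Lemma 7.** *One can choose $F$ and a set $\Sigma$ of finite measure such that, for $r\notin\Sigma$:*

* *$T(r,g)=O(T(r))$ for $g\in K$, and $T(r,g)=o(T(r))$ for $g\in K_0$;*
* *$m(r,\phi^{(j)}/\phi)=o(T(r))$ for all $j$ and all $\phi=F_0^eg$ with $e\ge0$ and $g\in K^\times$.*

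*Proof.* Let $z_1,z_2,\dots$ be the zeros of $F_0$ in $|z|\ge1$, ordered by modulus and repeated by multiplicity. Multiplying $F$ by a zero-free entire function, we make $F_0$ a polynomial times the product of the Weierstrass factors at $z_\nu$ of genus $p_\nu=\lceil\sqrt\nu\,\rceil$. For $|z|=r\ge2$,
$$\frac{F_0'}{F_0}=O(1)+\sum_\nu\frac{(z/z_\nu)^{p_\nu}}{z-z_\nu},$$
and hence
$$\int_0^{2\pi}\Big|\frac{F_0'}{F_0}(re^{i\vartheta})\Big|^{1/2}d\vartheta=O\Big(1+\sum_\nu\big(r/|z_\nu|\big)^{p_\nu/2}\Big).$$

Put $\rho=r+1/T(r)$. Borel's lemma gives $\|\,T(\rho)\le2T(r)$. By the first main theorem,
$$\log^+(\rho/|z_\nu|)\le\min\big(3T(r)/\nu,\ \log\rho\big)\le\sqrt{3T(r)\log\rho/\nu}.$$
The last sum is therefore at most
$$e^{\sqrt{3T(r)\log\rho}}\sum_\nu(r/\rho)^{\sqrt\nu/2}=e^{o(T(r))}\,O\big(r^2T(r)^2\big).$$
Concavity of the logarithm gives $\|\,m(r,F_0'/F_0)=o(T(r))$.

The remaining assertions follow from the lemma on the logarithmic derivative. On a finitely generated subfield one exceptional set suffices: apply Borel's lemma to the sum of the characteristics of the generators. Since $K$ is a countable increasing union of such subfields, we take for $\Sigma$ the union of suitable tails of their exceptional sets. ∎

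Choose any sequence $r_l\to\infty$ outside $\Sigma$. Let $\lim$ denote the limit along a nonprincipal ultrafilter on this sequence. For a point $s$ of a projective space over $K$, put
$$h(s)=\lim\frac{T_s(r)}{T(r)}.$$
The height $h(W)$ of a linear subspace is that of its Plücker point.

A *model* is a smooth projective variety $\bar Y$ whose function field is a subfield of $K$, and on which $x=[F]$ defines a morphism to $\mathbb P^n$. It carries a tautological Zariski dense curve $\varphi:\mathbb C\to\bar Y$. For a line bundle $\mathcal M$ put
$$\deg\mathcal M=\lim\frac{T_\varphi(r,\mathcal M)}{T(r)}.$$
This is finite and additive, and depends only on $c_1(\mathcal M)$. It is nonnegative on effective divisors and compatible with pullback to higher models. The bundle $L=x^*\mathcal O(1)$ has degree $1$.

We let $Y$ be $\bar Y$ minus finitely many prime divisors of degree zero. Then $\deg$ descends to $\operatorname{Pic}Y$. To *refine* $Y$ means to take its preimage in a higher model and remove further such divisors. We use two facts.

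**(D1)** Let $s_0,\dots,s_m$ be sections of $\mathcal M$ on $Y$, not all zero, with greatest common divisor $R$. Then $h([s])\le\deg\mathcal M-\deg R$. Equality holds if $[s]$ is a morphism on $\bar Y$.

This is the first main theorem.

**(D2)** Let $\sigma$ be a rational section, with coefficients in $K$, of a hermitian vector bundle $\mathcal V$ on $\bar Y$. Suppose that along $\varphi$ it is holomorphic and that $\int\log^+\|\sigma(re^{i\vartheta})\|\,d\vartheta=o(T(r))$ for $r\notin\Sigma$. Then $\sigma$ is regular on a refinement of $Y$.

Indeed, on a higher model $[\sigma:1]$ is a section of the bundle of lines in $\mathcal V\oplus\mathcal O$. The preimage of the hyperplane at infinity is the polar divisor of $\sigma$. The curve omits this divisor, and $\log^+\|\sigma\|$ is a Weil function for it. So it has degree zero.

Any finitely many elements of $K_0^\times$ become units after refinement, since they have height zero. We arrange this for the nonzero coefficients of $\mathbf Q$ and for the resultants of any $n+1$ of the $Q_i$.

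Put $\mathcal J(e)=L^e\otimes\mathbb C[t]/(t^{k+1})$. The Taylor expansion of $F(z+t)$, divided by $F_0(z)$ and multiplied by the section $x_0$ of $L$, defines a rational section $x(t)$ of $\mathcal J(1)^{n+1}$. By Lemma 7 and (D2), we may assume that it is regular.

### Slopes

We work with coherent sheaves on $Y$ modulo subsets of codimension at least two, and put $\deg\mathcal F=\deg\det\mathcal F$. For $a\ge0$, write
$$\mathcal F\ge-a\quad\text{if every quotient }\mathcal Q\text{ of }\mathcal F\text{ has }\deg\mathcal Q\ge-a\operatorname{rk}\mathcal Q.$$
This property passes to quotients and extensions. Torsion sheaves and trivial bundles are $\ge0$.

We use the tensor product theorem [GKP, Theorem 4.2]: on a smooth complex projective variety, for any real curve class that is nonnegative on effective divisors, the maximal slope is additive under reflexive tensor products. Extending sheaves to $\bar Y$ and dualizing, we obtain:

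**(D3)** If $\mathcal T\ge-a$ is torsion free and $\mathcal T^{\otimes\nu}$ has a nonzero map to a line bundle $\mathcal M$, then $\deg\mathcal M\ge-a\nu$.

## 5. Deformations of small cost

**Lemma 8.** *After refining $Y$, there are subbundles $\mathcal W_j\subset S_\delta\otimes\mathcal O_Y$, $0\le j\le k$, with $\mathcal W_j\ge-\varepsilon$, such that evaluation at $x(t)$ maps $\mathcal W_j$ into $t^j\mathcal J(\delta)$ but not into $t^{j+1}\mathcal J(\delta)$.*

*Proof.* Let $S\subset S_\delta$ be a complement to the forms vanishing on $f$. For $\tau\in S\otimes K$, let $o(\tau)$ be the order in $t$ of the series $\tau_z(F(z+t))$. A basis of $S$, evaluated at $F$, has nonzero Wronskian. Hence $o(\tau)<\infty$ for $\tau\ne0$, and
$$W^*=\{\tau:o(\tau)\ge k+1\}$$
has dimension $H_f(\delta)-k-1$. Its Plücker coordinates are minors of the evaluation matrix, and these are sections of $L^{(k+1)\delta}$. By (D1) and (T1),
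$$h(W^*)\le(k+1)\delta\le\varepsilon\dim W^*.$$

Choose a nonzero subspace $W\subset W^*$ of least dimension with $h(W)\le\varepsilon\dim W$. On any model where its Plücker map is a morphism, $W$ defines a subbundle $\mathcal W$ of degree $-h(W)$. Let $\mathcal W'$ be a saturated subsheaf with generic fibre $W'\subsetneq W$. By (D1) and minimality,
$$\deg\mathcal W'\le-h(W')\le-\varepsilon\dim W'.$$
Therefore $\mathcal W\ge-\varepsilon$.

Let $W^{(m)}$ be the span of the derivatives of order at most $m$ of elements of $W$, differentiating the coefficients. We have
$$\tau'_z(F(z+t))=(\partial_z-\partial_t)\,\tau_z(F(z+t)).$$
So if $k'\ge k+1$ is the minimum of $o$ on $W$, its minimum on $W^{(m)}$ is exactly $k'-m$ for $0\le m\le k'$.

Refine so that the Plücker maps of these finitely many spaces are morphisms, giving subbundles $\mathcal W^{(m)}$. Differentiation induces a $K$-linear surjection
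$$W^{(m)}\to W^{(m+1)}/W^{(m)}.\tag{6}$$
Along the curve, (6) is the derivative of the holomorphic map from $\mathbb C$ to the Grassmannian defined by $W^{(m)}$. It is thus holomorphic, with norm $O(\max|g'/g|)$, where $g$ runs over the nonzero ratios of Plücker coordinates.

By Lemma 7 and (D2), all the maps (6) become regular after a further refinement. Their cokernels are torsion, so induction gives $\mathcal W^{(m)}\ge-\varepsilon$. Take $\mathcal W_j=\mathcal W^{(k'-j)}$. ∎

The proof applies equally on any further refinement. Put $\phi_i=Q_i(F)$. We refine once more so that $[\phi_i:\phi_i':\dots:\phi_i^{(k)}]$ is a morphism on $\bar Y$ whenever $\phi_i\not\equiv0$. **From now on $Y$ is fixed.**

Let $y_0,y_1$ be general complex linear forms. For $e\ge\delta$, form the external direct sum
$$E_e=S_e\oplus\bigoplus_{s=0}^\delta\bigoplus_{j=0}^k\mathbb C\,t^jy_0^{e-s}y_1^s.$$
Call a map of sheaves *$c$-onto* if it is surjective and its kernel is $\ge-c$.

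**Lemma 9.** *For every $e\ge\delta$, evaluation at $x(t)$ is a $c$-onto map $E_e\otimes\mathcal O_Y\to\mathcal J(e)$.*

*Proof.* We use three formal properties.

* (a) A composite of $c$-onto maps is $c$-onto.
* (b) A map of finitely filtered sheaves is $c$-onto if its graded pieces are.
* (c) If $\mathcal A\ge-c$ and a composite $\mathcal A'\to\mathcal A\to\mathcal B$ is $c$-onto, then so is $\mathcal A\to\mathcal B$.

In (a) and (b) the kernel is an extension of the given kernels. In (c) it is an extension of a quotient of $\mathcal A$ by a quotient of the given kernel.

*The case $e=\delta$.* Outside codimension two, the map $\mathcal O^{\delta+1}\to L^\delta$ given by the monomials $y_0^{\delta-s}y_1^s$ is pulled back from $\mathbb P^1$. It is surjective with kernel $(L^{-1})^{\oplus\delta}$. Filtering by powers of $t$, (b) shows that evaluation on the second summand of $E_\delta$ is $c$-onto. Now apply (c).

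*The step from $e-1$ to $e$.* Evaluation maps the first of the following exact sequences to the second:
$$0\to E_{e-1}\otimes\mathcal O\xrightarrow{\ y_0\ }E_e\otimes\mathcal O\to(S_e/y_0S_{e-1})\otimes\mathcal O\to0,$$
$$0\to\mathcal J(e-1)\xrightarrow{\ y_0(x(t))\ }\mathcal J(e)\to\mathcal C\to0.$$
By (b), it suffices to show that the map to $\mathcal C$ is $c$-onto.

Let $Z$ be the divisor of $y_0(x(0))$, which has degree $1$. The $t$-adic filtration of $\mathcal C$ has $k+1$ graded pieces, each equal to $L^e|_Z$. Multiplication by $y_1^{e-\delta}$, followed by evaluation, maps $\mathcal W_j$ to the $j$-th piece.

This map is surjective. Indeed, the coefficient of $t^j$ gives a nonzero map $\mathcal W_j\to L^\delta$. Since $y_0,y_1$ are general, neither this map nor $y_1$ vanishes on a component of $Z$.

The kernel contains $\mathcal W_j(-Z)$ with torsion quotient, so it is $\ge-(1+\varepsilon)$. By (b), $\bigoplus_j\mathcal W_j\to\mathcal C$ is $c$-onto. It factors through the trivial bundle $(S_e/y_0S_{e-1})\otimes\mathcal O$, and (c) finishes the proof. ∎

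## 6. Proof of Proposition 4

**Lemma 10.** *Let $R=\sum\varrho_\Gamma\Gamma$ be an effective divisor on $Y$ with $\deg R\le d$. Suppose that for each component $\Gamma$ there is an index $i=i(\Gamma)$ such that all $k+1$ coefficients of $\mathbf Q_i(x(t))$ vanish to order at least $\varrho_\Gamma$ along $\Gamma$. Then $\deg R\le\gamma_0$.*

*Proof.* Choose $y_0,y_1$ as in Lemma 9, with $y_0(x(0))$ not vanishing on any component of $R$. Take $\ell,A,B$ from (T2). By Lemma 6 there is an auxiliary polynomial $P$ for $\theta=(B,y_0,y_1)$ whose coefficients are regular on $Y$. Let $e\le e_1N$ be its degree in $w$, and put $\mu=\lceil N\log\Lambda\rceil$.

*Step 1: the leading form.* Put $\bar w=\ell(x(t))$ and $\alpha=A(\bar w)$. Then $B(\bar w)=\alpha\,x(t)$, and $\alpha$ is invertible at the generic point of $Y$. For $\zeta\in\mathcal J(2-\beta)^{p+1}$, Taylor's formula gives
$$B(\bar w+\alpha\zeta)=\alpha\,\big(x(t)+\xi(\zeta)\big),\tag{7}$$
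where $\xi$ is a polynomial with regular coefficients and no constant term.

On the vector bundle
$$\mathcal E=\mathcal J(2-\beta)^{p+1}\oplus(E_d\otimes\mathcal O_Y),$$
with fibre coordinates $(\zeta,b,\tau)$, consider the $L^e$-valued polynomial
$$\tilde P(\zeta,b,\tau)=P(\bar w+\alpha\zeta,b,\tau).$$
At the generic point this substitution is an affine change of variables. By (A1) and (A2), the lowest nonzero homogeneous part $\tilde P_\nu$ has degree
$$\nu\le(e_1+e_2)N.$$

*Step 2: the sheaf of deformations.* Put
$$\Phi_i=\Big(\mathbf Q_i+\tau+\sum_sb_s(t)y_0^{d-s}y_1^s\Big)\big(x(t)+\xi(\zeta)\big).$$
Define a map $\mathcal E\to\mathcal J(d)|_R$ by the linear part of $\Phi_{i(\Gamma)}$ along each $\Gamma$. Let $\mathcal T$ be its kernel, a subsheaf of full rank.

On $E_d\otimes\mathcal O_Y$ this map is evaluation followed by restriction to $R$. Evaluation is $c$-onto by Lemma 9. Restriction is $c$-onto because $\deg L^d(-R)\ge0$. Also $\mathcal E\ge-c$, since $c\ge\beta$. Properties (a) and (c) give
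$$\mathcal T\ge-c.$$

*Step 3: divisibility.* We claim that $\tilde P_\nu$ maps $\mathcal T$ into $L^e(-\mu R)$. Fix $\Gamma$, with local ring $O$ and uniformizer $\pi$. Write $\varrho=\varrho_\Gamma$ and $i=i(\Gamma)$, and trivialize $L$ over $O$. By (3) and (7), our substitution turns $\Psi_i$ into
$$\tilde\Psi=\sum_j\tilde\Psi_jt^j=\frac{\Phi_i}{y_0(x(t)+\xi(\zeta))^d}.$$

Since $y_0(x(0))$ is a unit of $O$, the $\tilde\Psi_j$ lie in $O[[\zeta]][b,\tau]$, and they can replace the $b_{0j}$ as polynomial variables of this ring. So the expansion of $\tilde P$ in the $\tilde\Psi_j$ has coefficients in this ring. By (A3), it has no term of degree less than $\mu$.

The constant term of $\tilde\Psi_j$ is divisible by $\pi^\varrho$, by hypothesis. Let $v_j$ be $\tilde\Psi_j$ minus its constant term. Then
$$\tilde P\in(\pi^\varrho,v_0,\dots,v_k)^\mu.$$
The $v_j$ belong to a system of formal coordinates over $O$, in which this ideal is homogeneous. Hence, writing $v_j^{\rm lin}$ for the linear parts,
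$$\tilde P_\nu\in(\pi^\varrho,v_0^{\rm lin},\dots,v_k^{\rm lin})^\mu.$$
Modulo $\pi^\varrho$, the series $\sum v_j^{\rm lin}t^j$ is a unit times the linear part of $\Phi_i$. So each $v_j^{\rm lin}$ takes values in $\pi^\varrho O$ on $\mathcal T$. This proves the claim.

*Step 4: conclusion.* Polarizing $\tilde P_\nu$ gives a nonzero map $\mathcal T^{\otimes\nu}\to L^e(-\mu R)$. By (D3),
$$\mu\deg R\le e+c\nu\le\big((1+c)e_1+ce_2\big)N\le\gamma_0\mu.\qquad∎$$

We now prove the proposition. If some $\phi_i$ vanished identically, Lemma 10 would apply to the divisor of any nonzero section of $L^d$. This would give $d\le\gamma_0$, contrary to (2). So $\phi_i\not\equiv0$ for all $i$.

Let $R_i$ be the greatest common divisor of the coefficients of $\mathbf Q_i(x(t))$. By (D1) and Lemma 7,
$$0\le d-\deg R_i=h\big([1:\phi_i'/\phi_i:\dots:\phi_i^{(k)}/\phi_i]\big)\le\lim\frac{N_f^{[k]}(r,Q_i)}{T(r)}.\tag{8}$$
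For the last inequality, note that at a zero of $\phi_i$ of order $m$ these quotients have poles of order at most $\min(m,k)$. The poles of $\phi_i$ contribute $o(T)$.

Lemma 10 gives $\deg R_i\le\gamma_0$ for each $i$. Let $R^{(i)}=\max(R_1,\dots,R_i)$. If $\deg R^{(i-1)}\le\gamma_0$, then $\deg R^{(i)}\le2\gamma_0\le d$, and Lemma 10 improves this to $\deg R^{(i)}\le\gamma_0$. Thus $\deg R^{(q)}\le\gamma_0$.

The resultants are units on $Y$, so no prime divisor lies in $n+1$ of the $R_i$. Hence $\sum R_i\le\min(q,n)R^{(q)}$, and (8) gives
$$qd-\min(q,n)\gamma_0\le\lim\sum_i\frac{N_f^{[k]}(r,Q_i)}{T(r)}.$$
The sequence of radii outside $\Sigma$ was arbitrary, so Proposition 4 follows. ∎

## 7. Choice of the types

If $H_f$ is large, we use jets of high order on $\mathbb P^n$. If $H_f$ is small, we parametrize $f$ through a projective space of much smaller dimension. We need two elementary lemmas.

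**Lemma 11.** *If $V\subset\mathbb P^n$ is irreducible of dimension at least $2$, then $H_V(sj)\ge s^2H_V(j)/6$ for all $s,j\ge1$.*

*Proof.* After a Veronese embedding we may assume $j=1$. A general hyperplane section $V'$ satisfies
$$H_V(s)-H_V(s-1)\ge H_{V'}(s),\qquad H_{V'}(1)=H_V(1)-1.$$
By Bertini's theorem $V'$ is irreducible, so the same holds for a general hyperplane section of $V'$. Summing twice gives $H_V(s)\ge(H_V(1)-2)s(s+1)/2$. Finally, $H_V(1)\ge3$. ∎

The next lemma is a version of Kronecker's classical parametrization.

**Lemma 12.** *Let $V$ be irreducible, with $H_V(J)<\binom{p_0+J}{J}$. Then there are positive integers $p\le p_0$ and $\beta\le J$ with $\binom{p+\beta}p\le2H_V(\beta)$, and forms $\ell,A,B$ as in (T2), such that $B(\ell(x))=A(\ell(x))x$ and $A(\ell(x))\not\equiv0$ on $V$.*

*Proof.* Call $(p,\beta)$ *dependent* if any $p+1$ linear forms satisfy a nontrivial homogeneous relation of degree $\beta$ on $V$. The pair $(p_0,J)$ is dependent. Choose a dependent pair below it that is minimal for the product order. Then $p,\beta\ge1$, and by minimality
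$$\binom{p+\beta}p=\binom{p+\beta-1}{p}+\binom{p-1+\beta}{p-1}\le H_V(\beta-1)+H_V(\beta).$$

Near a general tuple $\ell$, choose a nonzero relation $G_\ell$ of degree $\beta$ depending regularly on $\ell$. Some partial derivative $A=\partial G_\ell/\partial w_a$ is nonzero. By minimality, $A(\ell(x))\not\equiv0$ on $V$.

In the identity $G_\ell(\ell(x))=0$ on $V$, replace $\ell_a$ by $\ell_a+\eta x_m$ and differentiate at $\eta=0$. This gives $A(\ell(x))x_m=B_m(\ell(x))$ on $V$, where $B_m$ is a form of degree $\beta$. ∎

### Proof of Theorem 1

Let $J$ be the least even integer with $J\ge\max(20000,n^{1/5})$. Put
$$\lambda=J^3+\lceil\log(qd)\rceil,\qquad\Delta=J\lambda=O\big(n^{4/5}+n^{1/5}\log(qd)\big).$$
Implied constants are absolute unless indicated. We prove the first assertion more generally for every transcendental $f$ whose image lies in no algebraic curve of degree at most $\Delta^n$.

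Let $V$ be an irreducible component, containing $f(\mathbb C)$, of the common zero set of the forms of degree $\Delta$ that vanish on $f$. Bézout's inequality gives $\deg V\le\Delta^n$, so $\dim V\ge2$. A form of degree at most $\Delta$ vanishes on $V$ if and only if it vanishes on $f$.

In both cases below we have $\delta\le\Delta$ and $k\le J^J\lambda$. In particular $\log(qdk)\le2\lambda$.

*Case I: $H_V(J)\ge J^{J/2}$.* Take
$$p=n,\quad\beta=1,\quad\varepsilon=1/J,\quad\delta=J\lambda,\quad\kappa=J^6\lambda,\quad\Lambda=J^{J/2-9}.$$
Then $\kappa\ge6(n+1)\lambda$, which gives the first inequality in (2). Condition (T1) follows from Lemma 11:
$$(k+1)(1+\delta/\varepsilon)\le2kJ^2\lambda=12J^{J/2-1}\lambda^2\le J^{J/2}\lambda^2/6\le H_f(\delta).$$
Here $c=1+1/J$ and $u/\kappa=O(J)$. Therefore
$$\gamma_0=\Big(2+\frac1J\Big)(n+2)\Big(1+O\Big(\frac{\log\lambda}{J\log J}\Big)\Big)+O(\Delta)=2n+O(\Delta),$$
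using $n\le J^5$ and $\log\lambda\le3\log J+\lambda/J^3$.

*Case II: $H_V(J)<J^{J/2}$.* Lemma 12 applies with $p_0=\lceil J^{3/2}\rceil$, since $\binom{p_0+J}J\ge(p_0/J)^J$. It gives (T2) for some $p\le p_0$ and $\beta\le J$ with
$$M:=\binom{p+\beta}p\le2H_V(\beta)<2J^{J/2}.$$
Put $\sigma=\lceil12\lambda/\beta\rceil$, and take
$$\varepsilon=\beta,\quad\delta=1440\sigma\beta,\quad\kappa=M\sigma,\quad\Lambda=10.$$
Then $\delta\le18720\lambda$. Since $M\ge(p+1)\beta/2$, we have $\kappa\ge6(p+1)\lambda$, which gives the first inequality in (2). Lemma 11 again gives (T1):
$$(k+1)(1+\delta/\varepsilon)\le2\cdot60M\sigma\cdot1440\sigma=(1440\sigma)^2M/12\le H_f(\delta).$$
Here $c=O(J)$ and $u/\kappa=2(n+1)/\sigma=O(J^3)$. Therefore
$$\gamma_0=O\big(J^{5/2}(J\log J+\log\lambda)+J\lambda\big)=O(\Delta),$$
using $\log\lambda\le\sqrt\lambda\le\lambda/J^{3/2}$.

We have obtained a finite list of types depending only on $n,q,d$. For suitable $C$ and $C_n$, each has $\gamma_0\le\gamma$ and jet order at most $C_n\log(2qd)$. The hypothesis on $d$ then makes Proposition 4 applicable to each of them. Intersecting the finitely many open sets proves (1).

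If $f$ has Zariski dense image, then $H_f(\delta)\ge\delta^n/n!$. Take $p=n$, $\beta=\varepsilon=1$ and $\Lambda=10$. Choose $\kappa=O_n(\log2qd)$ satisfying the first inequality in (2), and put $\delta=\lceil(2\,n!\,(k+1))^{1/(n-1)}\rceil$. Then (T1) holds, and
$$\gamma_0=O_n(\log k+\delta)=O_n\big((\log2qd)^{1/(n-1)}\big).$$
Proposition 4 gives the last assertion. ∎

### Proof of Theorem 2

By the preceding proof, for transcendental $f$ it remains to treat curves contained in an irreducible algebraic curve $\Gamma$ of degree at most $\Delta^n$. Let $g$ be the genus of its normalization $\tilde\Gamma$. For very general $D$ of degree $d\ge2n+1$, two facts are known.

* If $\Gamma\subset D$, then $g\ge2$ (Ein [E]; see also Voisin [V]).
* If $\Gamma\not\subset D$, and $\iota$ is the number of points of $\tilde\Gamma$ over $D$, then $2g-2+\iota\ge(d-2n)\deg\Gamma$ (Pacienza–Rousseau [PR]).

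Curves of bounded degree form finitely many algebraic families. So the equations for which one of these facts fails, for some $\Gamma$ of degree at most $\Delta^n$, form a constructible set. That set misses a very general equation, and hence is not dense.

Take $D$ outside its closure. The first fact shows that $f(\mathbb C)\not\subset D$. The second, with the classical second main theorem on $\tilde\Gamma$, gives
$$\|\quad(d-2n)T_f(r)\le N_f^{[1]}(r,D)+o(T_f(r)).$$
This proves all three assertions for transcendental $f$. For rational $f$, apply them to $f\circ\exp$ and use $\delta_f(D)\le\delta_{f\circ\exp}(D)$. ∎

### Proof of Corollary 3

For large $C'$, the inequality $d\ge2n+C'n^{4/5}$ implies $d>\gamma$. By Theorem 2, neither $D$ nor its complement contains a nonconstant entire curve. So $D$ is hyperbolic by Brody's theorem [Br], and its complement is hyperbolically embedded by Green's theorem [G]. ∎

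## References

[B] D. Brotbek, *On the hyperbolicity of general hypersurfaces*, Publ. Math. IHÉS 126 (2017).

[BD] D. Brotbek, Y. Deng, *Kobayashi hyperbolicity of the complements of general hypersurfaces of high degree*, Geom. Funct. Anal. 29 (2019).

[BK] G. Bérczi, F. Kirwan, *Non-reductive geometric invariant theory and hyperbolicity*, Invent. Math. 235 (2024).

[Br] R. Brody, *Compact manifolds and hyperbolicity*, Trans. Amer. Math. Soc. 235 (1978).

[D] J.-P. Demailly, *Holomorphic Morse inequalities and the Green–Griffiths–Lang conjecture*, Pure Appl. Math. Q. 7 (2011).

[DQ] G. Dethloff, S. D. Quang, *A new degenerated second main theorem for meromorphic mappings with hypersurfaces*, arXiv:2609.17142.

[DT] G. Dethloff, T. V. Tan, *A second main theorem for moving hypersurface targets*, Houston J. Math. 37 (2011).

[E] L. Ein, *Subvarieties of generic complete intersections*, Invent. Math. 94 (1988); *II*, Math. Ann. 289 (1991).

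[ES] A. Eremenko, M. Sodin, *The value distribution of meromorphic functions and meromorphic curves from the point of view of potential theory*, St. Petersburg Math. J. 3 (1992).

[G] M. Green, *The hyperbolicity of the complement of $2n+1$ hyperplanes in general position in $\mathbb P_n$, and related results*, Proc. Amer. Math. Soc. 66 (1977).

[GHX] B. Guo, L. Hou, S.-Y. Xie, *Kobayashi hyperbolicity conjecture*, arXiv:2612.13488.

[GKP] D. Greb, S. Kebekus, T. Peternell, *Movable curves and semistable sheaves*, Int. Math. Res. Not. (2016).

[H] D. T. Huynh, *Some variants of the generalized Borel theorem and applications*, arXiv:2407.16163.

[HVX] D. T. Huynh, D.-V. Vu, S.-Y. Xie, *Entire holomorphic curves into projective spaces intersecting a generic hypersurface of high degree*, Ann. Inst. Fourier 69 (2019).

[M] M. McQuillan, *Diophantine approximations and foliations*, Publ. Math. IHÉS 87 (1998).

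[PR] G. Pacienza, E. Rousseau, *On the logarithmic Kobayashi conjecture*, J. Reine Angew. Math. 611 (2007).

[R] M. Ru, *A defect relation for holomorphic curves intersecting hypersurfaces*, Amer. J. Math. 126 (2004).

[S] Y.-T. Siu, *Hyperbolicity of generic high-degree hypersurfaces in complex projective space*, Invent. Math. 202 (2015).

[V] C. Voisin, *On a conjecture of Clemens on rational curves on hypersurfaces*, J. Differential Geom. 44 (1996); correction, 49 (1998).
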